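\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lm}{Lemma}[section]
\newtheorem{pr}[lm]{Proposition}
\newcommand{\E}{\mathbf E}
\newcommand{\Pp}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\mathrm{poly}}

\begin{document}
\title{\bf Finding a Nash equilibrium of a negatively correlated random game in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Zero-sum games are easy to solve because they are convex. Random games with independent payoffs are easy because they have equilibria of very small support. Between them lie the Gaussian games in which the two payoffs in each cell have correlation $\rho\in(-1,0)$. Neither method applies to these games, and they are a standard hard benchmark for equilibrium computation. We prove that, for every such $\rho$, a randomized algorithm finds an exact Nash equilibrium in polynomial time, with probability tending to one. The equilibrium uses a constant fraction of all strategies. Together with known results, this gives a polynomial-time algorithm for every correlation in $[-1,1]$. The algorithm is a random walk that follows the curve shortening flow backwards in time.
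\end{abstract}

\section{Introduction}

Every finite game has a mixed Nash equilibrium, but no efficient way of finding one is known. Random games are the natural setting in which to ask whether this difficulty is typical.

\subsection{Computing a Nash equilibrium}

For two players the problem is PPAD-complete \cite{DGP,CDT}, and it remains hard after a random perturbation of constant size \cite{BBHR}. For independent Gaussian or uniform payoffs, B\'ar\'any, Vempala and Vetta \cite{BVV} find an equilibrium in polynomial time with high probability. For independent win-lose payoffs, Collevecchio, Lugosi, Vetta and Zhang \cite{CLVZ} obtain expected polynomial time at almost all densities. Both papers show that a very small equilibrium exists and then find it by enumeration. This leaves open whether a random game is tractable when that shortcut is unavailable.

The standard test case is the \emph{covariant game} of Rinott and Scarsini \cite{RS}. The cells $(A_{ij},B_{ij})$ of the $n\times n$ payoff matrices are independent pairs of standard Gaussians with correlation $\rho$. For $\rho>0$ there are pure equilibria with high probability, and for $\rho<0$ there are none \cite{RS}. For $\rho=-1$ the game is a linear program. For $-1<\rho<0$, replica calculations predict exponentially many equilibria of linear support \cite{Berg}. Experiments place covariant games among the hardest instances for both the Lemke--Howson algorithm and support enumeration \cite{GAMUT,PNS,CDP}. To our knowledge, no polynomial bound was known for any $\rho\in(-1,0)$.

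\subsection{Overview and results}

\begin{theorem}\label{main}
For every $\rho\in(-1,0)$ there is a randomized algorithm that runs in time polynomial in $n$ and, with probability $1-o(1)$, outputs an exact Nash equilibrium of the $n\times n$ covariant game with correlation $\rho$. Both supports have size $\Theta(n)$.
\end{theorem}

By the results just quoted, an equilibrium can therefore be found in polynomial time, with high probability, for every fixed $\rho\in[-1,1]$. We count operations on real numbers, and use Gaussian sampling, standard numerical linear algebra, and linear programs with inverse-polynomial slack as subroutines. The output is verified exactly. The algorithm and its exponent depend on $\rho$, and its constants are far too large for practical use. We do not claim polynomial \emph{expected} time.

Here is the idea. Represent each pure strategy by the point (weight, slack) in the plane. At an equilibrium all these points lie on the boundary of the positive quadrant. We keep them on a smooth curve that shrinks onto this boundary. At some stage the equations for following the curve become singular. We use the singular directions to make the points diffuse along the curve. This is consistent when the curve moves by its curvature.

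That gives an approximate equilibrium. To make it exact, we modify the diffusion so that it has a few degrees of freedom to spare. These allow us to fix strategies permanently and to replace them by rows that the algorithm has hardly looked at. The number of undecided strategies then falls geometrically. Table~\ref{tab} lists the stages.

\begin{table}[h]
\centering
\begin{tabular}{c|c|c}
 & Undecided strategies at the end & Method\\ \hline\hline
Regime 0: Section \ref{s:0} & a small fraction & curve shortening flow\\ \hline
Regime 1: Section \ref{s:1} & a small fraction, rows only & a flow with a surplus\\ \hline
Regime 2: Section \ref{s:2} & $O((\log\log n)^2)$ & fresh rows at every scale\\ \hline
The last gap: Section \ref{s:3} & none & repetition and sprinkling\\ \hline
\end{tabular}
\caption{The stages of the algorithm.}\label{tab}
\end{table}

\subsection{Related work on random games and random equations}

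McLennan and Berg \cite{MB} computed the expected number of equilibria when $\rho=0$. Our methods come mostly from other areas. Building a solution from small martingale increments is due to Subag \cite{Subag} and Montanari \cite{Mon}; Huang, Sellke and Sun \cite{HSS} develop the associated control problems for perceptron models. Our starting point is found by Bolthausen's iteration \cite{Bol}. These methods give approximate solutions. Montanari and Subag \cite{MS} solve random polynomial systems exactly when there are $O(\sqrt{n\log n})$ more unknowns than equations, whereas our system is square.

The martingale representation of curvature flow is from \cite{BCQ,ST}, and the self-similar curve we use is classical \cite{EH}. Keeping fresh randomness for ever smaller stages goes back to Kim and Roche \cite{KR}. Freezing coordinates during a Gaussian walk is from Lovett and Meka \cite{LM}.

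\section{Nash equilibria in covariant games}

\subsection{Preliminaries}

Fix $\rho\in(-1,0)$. A \emph{line} is a row or a column. Given weights $x,y\in\R^n$ and values $v,v'$, the \emph{slack} of row $i$ is $v-(Ay)_i/\sqrt n$, and that of column $j$ is $v'-(B^\top x)_j/\sqrt n$. The \emph{position} $(z,w)$ of a line is its weight and its slack. If $x,y\ne0$ and every position lies on one of the two nonnegative half-axes, then normalizing $x$ and $y$ gives a Nash equilibrium. Row weights and column slacks form the \emph{$x$-side}. Column weights and row slacks form the \emph{$y$-side}.

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, $P_H$ for the projection on $H$, and $G^+$ for the pseudoinverse. A statement holds \emph{overwhelmingly} at scale $m$ if, for each fixed $\Lambda$ and large $m$, it fails with probability at most $e^{-\Lambda m}$. Constants written $C_*$ may depend on $\Lambda$; those written $C,c$ may not. Such statements survive a union bound over $e^{O(m)}$ cases.

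\begin{lm}\label{gauss}
Let $G$ be a $p\times q$ standard Gaussian matrix. The following hold overwhelmingly.
\begin{enumerate}
\item[(a)] If $p+q\asymp m$, then $\|G\|\le C_*\sqrt m$, and all but $C_*$ singular values are at most $2(\sqrt p+\sqrt q)$.
\item[(b)] If also $q-p\asymp m$, then $\|G^+\|\le C_*/\sqrt m$. For a fixed bounded diagonal matrix $D$,
\[\|DG^+\|_F^2\le \frac{p\,\|D\|_F^2}{q(q-p)}+o(1).\]
\item[(c)] For fixed $P,Q$ we have $\|PGQ\|_F\le\|P\|_F\|Q\|_F+C_*\sqrt m\,\|P\|\|Q\|$. If $q=O(m)$, then $\|PG\|\le\|P\|_F+C_*\sqrt m\,\|P\|$.
\end{enumerate}
\end{lm}
\begin{proof}
Parts (a) and (c) follow from Gaussian concentration; the sum of the $j$ largest singular values is $\sqrt j$-Lipschitz. For (b), use $\Pp(\|G^+\|\ge te\sqrt q/(q-p+1))\le t^{-(q-p+1)}$ and $\E\|G^+\|_F^2=p/(q-p-1)$, both in \cite[Section 10]{HMT}. The rows of $G^+$ are exchangeable. On the set $\|G^+\|\le C_*/\sqrt m$, the function $\|DG^+\|_F$ is $O(1/m)$-Lipschitz, so it concentrates with tails $e^{-\Omega(m^2t^2)}$.
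\end{proof}

We also use \emph{state evolution}, in the form of the Master Theorem of \cite{Yang}; see also \cite{GB}. Take independent matrices with independent $N(0,1/m)$ entries and dimensions proportional to $m$. Generate finitely many vectors from Gaussian seeds, by coordinatewise Lipschitz maps and by products with the matrices and their transposes. Then the joint empirical law of the coordinates converges, with all moments. In the limit,
\[
Gf=(\text{the \emph{field} of }Gf)+\sum_g g\cdot\frac1m\sum_j\E\frac{\partial f_j}{\partial(\text{field of }G^\top g)_j},
\]
where the sum is over earlier products $G^\top g$. The fields are centred and jointly Gaussian. Those of $Gf$ and $Gf'$ have covariance $\lim f\cdot f'/m$. Fields of different matrices, or of $G$ and $G^\top$, are independent of each other and of the seeds. Splitting into blocks allows finitely many types of coordinate, and linearity allows correlated matrices.

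\subsection{A generic step}

In this subsection $A$ and $B$ have $\Theta(m)$ rows and columns, and correlation $\rho_j$ in column $j$. Put $\varrho=\operatorname{diag}(\rho_j)$. Each line $\ell$ has a standard Gaussian vector $\beta_\ell\in\R^4$. Write $\eta_\ell=\beta_{\ell1}$ and $\xi_\ell=-\beta_{\ell2}$. An \emph{array} assigns a linear form in $\beta_\ell$ to each row, or to each column. For arrays put $\ip fg=m^{-1}\sum_\ell\E f_\ell g_\ell$, $\|f\|^2=\ip ff$ and $\hat f=f/\|f\|$.

\begin{lm}\label{step}
Let $x,u$ be row arrays and $y,u'$ column arrays with bounded coefficients. Suppose that $\|x\|,\|y\|$ are bounded below and $\|u\|,\|u'\|\le1$. Define
\begin{equation}\label{adm}
\begin{aligned}
\mathsf a&=\|y\|\xi+\ip y\eta u+\big(\ip{\varrho y}\xi-\ip{\varrho^2y}\eta\ip{\hat x}u\big)\hat x,\\
\mathsf b&=\|x\|\xi+\ip x\eta u'+\big(\ip x\xi-\ip x\eta\ip{\varrho\hat y}{u'}\big)\varrho\hat y.
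\end{aligned}
\end{equation}
Fix $\eps>0$. Overwhelmingly, one can compute from $A,B$ a centred Gaussian law for $\beta=(\beta_\ell)$, with covariance at most $C_*I$, such that each $\beta_\ell$ is standard and
\[\E_\beta\big[\,|Ay(\beta)/\sqrt m-\mathsf a(\beta)|^2+|B^\top x(\beta)/\sqrt m-\mathsf b(\beta)|^2\,\big]\le\eps m.\]
\end{lm}
\begin{proof}
Start with independent vectors $\beta^0_\ell$. Evaluating the arrays at $\beta^{t-1}$ gives vectors $x^t,y^t,u^t,u'^t$. On the rows, let $\xi^t$ be the field of $A\hat y^t/\sqrt m$. Let $\eta^t$ be the field of $Bu'^t/\sqrt m$, minus $\ip{\varrho\hat y}{u'}\xi^t$, plus independent noise that brings its variance up to one. On the columns do the same with $B^\top\hat x^t/\sqrt m$ and $A^\top u^t/\sqrt m$, subtracting $\rho_j\ip{\hat x}u\xi^t$. The other coordinates of $\beta^t$ are fresh seeds.

By rounding and passing to subsequences, we may assume for the limit calculation that there are finitely many types with convergent frequencies. State evolution shows inductively that $\beta^0,\beta^1,\dots$ become independent and standard within each type. It also shows that $Ay^t/\sqrt m$ and $B^\top x^t/\sqrt m$ are given by \eqref{adm}, with $\xi^t$ in the first term and the vectors of time $t-1$ in the others. Put $\beta=T^{-1/2}\sum_{t\le T}\beta^t$. By linearity, the shift of indices leaves a mean squared error $O(1/T)$ per line.

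The vector $\beta$ is linear in the seeds, and its coefficient matrix is a fixed polynomial in $A/\sqrt m$, $B/\sqrt m$ and their transposes. Restrict to the event that these have bounded norm. The covariance $\Sigma_\ell$ of $\beta_\ell$ is then $O(m^{-1/2})$-Lipschitz in $(A,B)$. Lines of one type are exchangeable, so $m^{-1}\sum_\ell\|\Sigma_\ell-I\|_F^2\to0$ in probability. The square roots of this quantity and of the mean squared error per line are $O(1/m)$-Lipschitz. Hence both are overwhelmingly small. Finally, replace $\beta_\ell$ by $\Sigma_\ell^{-1/2}\beta_\ell$ if $\|\Sigma_\ell-I\|\le1/2$, and by a fresh vector otherwise.
\end{proof}

\subsection{Following a plan}\label{s:plan}

A \emph{plan} for a line consists of a random initial state and a square-integrable martingale $dX_t=K_t\,d\beta_t$ in the plane, on a bounded time interval. Here $\beta$ is a Brownian motion in $\R^4$, and $K_t$ is a predictable matrix with rows $K_1,K_2$. The algorithm uses a \emph{table}. This is an approximation of the plan, to accuracy $\eps$ in $L^2$, by finite-valued functions of the initial state and of finitely many increments of $\beta$. Its positions are chosen among those the plan can take.

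To \emph{follow} the plans, cut time into steps of length at most $1/n$. In each step, read the weight arrays $x,y$ from $K_1$, draw the increments of all the $\beta_\ell$ from Lemma~\ref{step}, and move the weights accordingly. The plans are \emph{admissible} if, at almost every time, there are $u,u'$ of norm at most one for which \eqref{adm} gives $\mathsf a=-K_2\beta$ on the rows and $\mathsf b=-K_2\beta$ on the columns. The inner products are here computed from the laws of the plans.

\begin{lm}\label{track}
While plans are followed, each $\beta_\ell$ is a standard Brownian motion. Given the initial states, a sum $\sum_\ell F_\ell(\beta_\ell)$ of terms with bounded variances has variance $O(m)$. Suppose the plans are admissible and the initial states have asymptotically the prescribed empirical law. Then, with probability $1-O(1/m)$, the actual and tabulated displacements differ by $o_\eps(1)m$ in squared norm.
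\end{lm}
\begin{proof}
A table allows $e^{O(m)}$ arrays, so Lemma~\ref{step} holds for all of them at once. Interpolate each step by a Brownian motion with the same covariance. Each $\beta_\ell$ is then standard, and the joint covariation rate is at most $C_*I$. Represent each $F_\ell$ as a stochastic integral against $\beta_\ell$. It\^o's isometry gives the variance bound.

Thus the empirical inner products are close to those of the plans, outside a set of times of length $o_\eps(1)$. At those exceptional times we do not move, and draw independent increments. At the other times, shrinking $u,u'$ slightly makes Lemma~\ref{step} applicable, and \eqref{adm} holds up to a small error. The accumulated error is a martingale with quadratic variation $o_\eps(1)m$ and bounded covariation rate. Its squared norm therefore has variance $O(m)$.
\end{proof}

\section{A self-similar curve}

For a convex curve, let $\mathbf t$ be the unit tangent, $\mathbf n$ the unit normal on the convex side, and $\kappa$ the curvature.

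\begin{lm}\label{curve}
There is a smooth convex curve $\Gamma$ in the open positive quadrant, symmetric in the diagonal and asymptotic to both axes, on which
\[\kappa(X)=X\cdot\mathbf n=\kappa_0\,e^{(\kappa_0^2-|X|^2)/2},\qquad \kappa_0<1.\]
As $\tau$ decreases at unit speed, the martingale $dX=\mathbf t\mathbf t^\top d(\beta_1,\beta_2)$ stays on $\sqrt\tau\,\Gamma$. If $\Xi'$ is obtained by running it from $\Xi\in\Gamma$ until $\tau=1/4$ and then doubling, then
\begin{equation}\label{decay}
2^{-1-\kappa_0^2}\kappa(\Xi)\le\E\kappa(\Xi')\le\kappa(\Xi)/2 .
\end{equation}
\end{lm}
\begin{proof}
Regard $P=X\cdot\mathbf n$ as a function of the normal angle. The condition $\kappa=P$ reads $P''+P=-1/P$. So $|X|^2+2\log P=P'^2+P^2+2\log P$ is constant. If $P$ has maximum $\kappa_0$, it falls to zero over the angle
\[\int_0^1\big(1-s^2+2\kappa_0^{-2}\log(1/s)\big)^{-1/2}ds.\]
This increases from $0$ with $\kappa_0$. Since $2\log(1/s)\le(1-s^2)/s$, at $\kappa_0=1$ it is at least $\pi(1-2^{-1/2})>\pi/4$. Choose $\kappa_0$ so that it equals $\pi/4$.

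The curve $\sqrt\tau\,\Gamma$ moves with half its curvature, so It\^o's formula gives the second claim. In the time $\log(1/\tau)$, the process $X/\sqrt\tau$ has generator $\mathcal Lf=\frac12(f''+(X\cdot\mathbf t)f')$ with respect to arclength. Now $\kappa'=-(X\cdot\mathbf t)\kappa$ and $(X\cdot\mathbf t)'=1+\kappa^2$. Hence $\mathcal L\kappa=-\frac12(1+\kappa^2)\kappa$, which gives \eqref{decay}.
\end{proof}

The smaller coordinate of $X\in\Gamma$ is at most $\sqrt2\,\kappa(X)$. Let $o$ be the point of $\Gamma$ on the diagonal. The \emph{core} is $\{X\in\Gamma:|X-o|\le\kappa_0/10\}$. Put $V(X)=e^{-|X|}$.

\begin{lm}\label{doubling}
Let $(\Xi_k)$ be a process that may be killed, let $H$ be a bounded set, and let $U(\xi)=e^{-c|\xi|}$. Suppose that, given the past, $\E U(\Xi_{k+1})\le CU(\Xi_k)^2$, and $\Pp(\Xi_{k+1}\in H)\ge c_R>0$ whenever $|\Xi_k|\le R\le L$. If $L$ is large, then $\E U(\Xi_k)/\Pp(\Xi_k\in H)$ never exceeds the larger of its initial value and a constant independent of $L$.
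\end{lm}
\begin{proof}
Call the numerator $N_k$ and the denominator $M_k$. We have $M_{k+1}\ge c'M_k$ and $N_{k+1}\le Ce^{-cR}N_k+CM_{k+1}/c_R$. Choose $R$ with $Ce^{-cR}\le c'/2$.
\end{proof}

The hypotheses hold when each step runs a uniformly elliptic martingale, on the real line or along the moving curve, for time $3/4$ and then doubles it.

\section{Regime 0: reaching the curve}\label{s:0}

Our first goal is to place almost all lines near a very small copy of $\Gamma$. Because of the correlation, the speed of diffusion is measured in a metric that changes with time.

\subsection{The choice of the metric}

For $p\in[0,1]$ and parameters $s,R$, put
\[N(p)^2=(1-p)^2+2sp(1-p)+Rp^2,\qquad \sigma_z=p/N,\qquad\sigma_w=(1-p)/N.\]
Let $\gamma=|\rho|/(1-|\rho|)$. Fix a small $R_0>0$ and then a much smaller $\tau_1>0$. We seek continuous functions $s(t),R(t)$ on $[0,1]$ with the following properties.
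\begin{enumerate}
\item[(i)] $F$ solves $\partial_tF+F_{aa}/(2N(F_a)^2)=0$. Its terminal value $F(1,a)$ is the $z$ for which $(rz,z-a)\in\sqrt{\tau_1}\,\Gamma$, where $r=\sqrt{R(1)}$.
\item[(ii)] $da_t=d\bar\beta_t/N(p_t)$, where $p_t=F_a(t,a_t)$ and $\bar\beta$ is a real Brownian motion. Put $z_t=F(t,a_t)$ and $w_t=z_t-a_t$. The number $a_0$ is chosen so that $\E z_1^2=1$.
\item[(iii)] $(s(t),R(t))$ maximizes $\E\log N(p_t)^2-R-s^2/\gamma$ over $s\ge0$ and $R\ge\max(s^2,R_0)$.
\end{enumerate}
Then $z,w$ are nonnegative martingales, with $dz=\sigma_zd\bar\beta$ and $dw=-\sigma_wd\bar\beta$.

The problem in (iii) is concave. Its maximizer is unique and depends continuously on the law of $p_t$. The optimality conditions, with the identity $\sigma_w^2+2s\sigma_z\sigma_w+R\sigma_z^2=1$, give
\begin{equation}\label{kkt}
R\le1,\qquad \E\sigma_z^2\le1,\qquad \E\sigma_z\sigma_w\le s/|\rho|,\qquad 1-\E\sigma_w^2\le3R/|\rho|.
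\end{equation}
If $\E\sigma_z^2=1$, they give $\E\sigma_z\sigma_w=s/\gamma$. If $R=s^2>R_0$, they give $s=|\rho|\E\sigma_z$.

\begin{lm}\label{metric}
The system (i)--(iii) has a solution. Every solution satisfies $R(t)\ge c$, where $c>0$ depends only on $\rho$.
\end{lm}
\begin{proof}
Take continuous $(s,R)$ in the admissible region, with $R\le1$. Equation (i) is uniformly parabolic with smooth data. It has a unique classical solution, depending continuously on $(s,R)$, with $0<F_a<1$ and with uniform H\"older bounds on $F_a$ \cite{LSU}. The quantity $\E z_1^2$ increases strictly from $0$ to $\infty$ with $a_0$, so (ii) is well defined. The maximizers in (iii) form an equicontinuous family. Schauder's theorem gives a fixed point.

We first show that $z_0\ge c$. Suppose instead that $\ell=\log(1/z_0)$ is large. For $h>0$, It\^o's formula gives $\int\E[\sigma_z^2;z_t\le h]\,dt\le2hz_0$. Markov's inequality gives $\E[\sigma_z^2;z_t>h]\le z_0/(hR)$. Let $\mathcal B=\{t:\sqrt R>600z_0\}$ and $h=1/(600z_0)$. Then $\int_{\mathcal B}\E\sigma_z^2\le1/200$. Since $\int(1-\E\sigma_z^2)=z_0^2$, the set $\mathcal B$ has length at most $1/100$.

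Next, $z_0w_0=\E z_1w_1+\int\E\sigma_z\sigma_w$, and $\E z_1w_1\le z_0$ when $\tau_1$ is small in terms of $R_0$. By It\^o's formula and Jensen's inequality,
\[\int\E[\sigma_z^2/z_t]\,dt=2\E[z_1\log(z_1/z_0)]\le4z_0\ell.\]
Cauchy--Schwarz now gives $\int_{\mathcal B}\E\sigma_z\le z_0\sqrt\ell/5$. Using \eqref{kkt} outside $\mathcal B$, we obtain $w_0\le C+\sqrt\ell/5$.

On the other hand, \eqref{kkt} shows that $w$ has quadratic variation at least $1/2$, except with probability $Cz_0^2$. A Brownian motion started at $w_0$ becomes negative by time $1/2$ with probability at least $ce^{-2w_0^2}$. As $w$ stays nonnegative, $w_0^2\ge\ell-C$. The two bounds conflict for large $\ell$, so $z_0\ge c$.

When $p_1<1/2$, the weight $z_1$ is tiny. So the Paley--Zygmund inequality gives $\Pp(p_1\ge1/2)\ge c$. The drift of $p_t$ is $(N'/N)\,d\langle p\rangle$, and $N'/N$ is uniformly bounded on $[0,1/2]$. Hence $1-e^{-C\min(p_t,1/2)}$ is a supermartingale, and $\E p_t\ge c$ for all $t$. Finally $p\le\sigma_z\sigma_w+\sqrt R\,\sigma_z$, so $\E p_t\le2\sqrt R/|\rho|$ by \eqref{kkt}.
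\end{proof}

We take $R_0$ below this constant, so the constraint $R\ge R_0$ is inactive.

\begin{lm}\label{terminal}
Let $\nu$ be the law of $(rz_1,w_1)/\sqrt{\tau_1}$ on $\Gamma$, and put $\delta_0=\nu(V)$. Let $\alpha_0$ be its mass below the diagonal. Then $\delta_0\le C\nu(\mathrm{core})$, $\delta_0\to0$ as $\tau_1\to0$, and $r^2=\alpha_0+O(\delta_0)$. The constants depend only on $\rho$.

There is $t_0\in(0,1)$ such that $R=s^2$ is constant on $[0,t_0]$, and $\E\sigma_z^2=1$ on $[t_0,1]$.
\end{lm}
\begin{proof}
The martingale $a_t$ is uniformly elliptic and $a_0$ is bounded. Put $\tau=1+\tau_1-t$. The first claim is Lemma~\ref{doubling} for $a_t/\sqrt\tau$ at the times $\tau=4^j\tau_1$. The second follows because $\tau^{-c}e^{-a_t^2/(C\tau)}$ is a supermartingale for suitable $c,C$.

At $t=1$ we have $\min(p,1-p)\le CV$. Hence $\E\sigma_z^2=\alpha_0/R+O(\delta_0)$. If $R=s^2$ there, then $s=|\rho|\E\sigma_z$ gives $R=|\rho|\alpha_0+O(\delta_0)$, contradicting \eqref{kkt}. So $R>s^2$ and $\E\sigma_z^2=1$ near $t=1$. This proves the third claim.

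Consider a component of $\{t:\E\sigma_z^2<1\}$. On it $R=s^2$, and $s(t)$ is the zero of $\Psi(\cdot,t)$, where
\[\Psi(s,t)=\E\frac{p_t}{1-p_t+sp_t}-\frac s{|\rho|}.\]
The formula for the drift of $p_t$ gives $\partial_t\Psi=0$ at $s=s(t)$, while $\partial_s\Psi<0$. So $s$ is constant on the component and $\sigma_z$ is a martingale there. Thus $\E\sigma_z^2$ is nondecreasing, and the component must contain $t=0$. The set is nonempty because $\int(1-\E\sigma_z^2)=z_0^2$.
\end{proof}

\subsection{An efficient algorithm for Regime 0}

\begin{pr}\label{reg0}
For suitable $v=v'$ and any fixed accuracy, one can find in polynomial time, with high probability, positions that are close in mean square to a sample of $(z_{t_0},w_{t_0})$. The process $(z_t,w_t)_{t_0\le t\le1}$ is an admissible plan for all lines.
\end{pr}
\begin{proof}
On $[0,t_0]$ we have $w_t=v-\bar\beta_t+sz_t$, where $v=w_0-sz_0$. Write $z_{t_0}=f(\bar\beta_{t_0})$. Then $f'=\sigma_z$ is bounded, $\E f^2=t_0$, $\E f'^2=1$ and $|\rho|\E f'=s$. Start from $x^{-1}=y^{-1}=0$ and $x^0=y^0=\sqrt{t_0}\,\one$, and iterate
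\[x^{k+1}=f(Ay^k/\sqrt n+sx^{k-1}),\qquad y^{k+1}=f(B^\top x^k/\sqrt n+sy^{k-1}).\]
By state evolution the arguments of $f$ become $N(0,t_0)$. The covariance of consecutive arguments evolves by $q\mapsto\E f(G)f(G')$, where $G,G'$ have variance $t_0$ and covariance $q$. This map is a power series with nonnegative coefficients. It is positive at $0$ and tangent to the diagonal at $t_0$. So the covariance tends to $t_0$, which proves the first claim.

For $t\ge t_0$, put $\cos\psi=\sigma_w+s\sigma_z$ and $\sin\psi=\sqrt{R-s^2}\,\sigma_z$. Drive the plan by $\bar\beta=\xi\cos\psi+\eta\sin\psi$. Then $x=y=\sigma_z\bar\beta$ has norm one, $\ip y\eta=\sqrt{R-s^2}$, and $\ip y\xi=s/\gamma+s=s/|\rho|$. We need $\mathsf a=\sigma_w\bar\beta$. The array $\mathsf a-\xi+sx=\bar\beta\cos\psi-\xi$ is orthogonal to $x$ and has squared norm $R-s^2$. It therefore equals $\ip y\eta u$ for some $u\perp x$ with $\|u\|\le1$. This is \eqref{adm}, and the columns are symmetric.
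\end{proof}

\section{Regime 1: a plan with a surplus}\label{s:1}

We now proceed in \emph{rounds} $k=0,1,\dots$. In round $k$ a position is written as $2^k\tau_1^{-1/2}(rz,w)$. In these units the round lasts for time $3/4$, and it ends by doubling all positions.

Let $\alpha$ be the fraction of lines that will end with positive weight, and put $\varsigma=r/\sqrt\alpha$. From now on $K$ is the volatility of a plan with its first row divided by $\varsigma$. Define its \emph{costs} and its \emph{surplus} by
\[\mathsf c_1=|K_1-e_1|^2,\qquad \mathsf c_2=|K_2-e_2|^2,\qquad \mathsf s(K)=1-\mathsf c_1-\mathsf c_2 .\]
Diffusion at unit speed along a curve has surplus $0$. A motionless line has surplus $-1$. We make the estimates with $\varsigma=1$, and account for the difference in Section~\ref{s:eff1}.

Fix $\vartheta$, $\lambda\in(1,2)$ and $\chi>1$ with $\chi/\lambda^2<\vartheta<2^{-1-\kappa_0^2}$. This is possible because $\kappa_0<1$.

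\subsection{One round}

A \emph{coin} with parameter $p$ is a continuous martingale that starts at $p$ and ends the round in $\{0,1\}$. It is driven by $\beta_3$ or $\beta_4$. By a deterministic time change, we make its variance grow linearly, at rate $\frac43p(1-p)$. The plan has large parameters $b_0,L$ and a small parameter $p_0$.

A \emph{live} line begins the round at $(1+\zeta)\Xi$, where $\Xi\in\Gamma$ and $|\zeta|\le1/b_0$. It is \emph{doomed} if $|\Xi|>L$, or if a schedule says so. Put $p=1$ for a doomed line, and $p=4|\zeta|+p_0$ otherwise. Let $Y=(1+\zeta/p)\Xi$. The line follows
\begin{equation}\label{round}
X_t=(1-I_t)(1+Z_t)\,\Xi_t+I_t\,Y_t ,
\end{equation}
whose ingredients are as follows.
\begin{itemize}
\item $\Xi_t$ is the martingale of Lemma~\ref{curve} started at $\Xi$, and $I$ is a coin with parameter $p$.
\item $Z=0$ unless $\Xi$ is in the core. In the core, $Z_t$ is the conditional expectation of $f(\beta^\perp_{3/4})$. Here $\beta^\perp=\int\mathbf n\cdot d(\beta_1,\beta_2)$, which is independent of $(\Xi_t)$. The function $f$ is odd, with $f'(u)=1/b_0$ for $b_0\le|u|\le b_0+1$ and $f'=0$ elsewhere.
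\item $Y_t=(1-I'_t)\,(|Y|_1+\varsigma\beta_{1,t},\,0)+I'_t\,(0,\,|Y|_1+\beta_{2,t})$. Here $I'$ is a second coin with parameter $\pi=\Xi_2/|\Xi|_1$. Each Brownian term is stopped once it has moved by $|\Xi|/8$.
\end{itemize}
If $I$ ends at $0$, the line stays live, with new state $\Xi=2\Xi_{3/4}$ and $\zeta=Z_{3/4}$. Otherwise it is \emph{retired}: it lies on an axis, at distance at least $5|\Xi|/8$ from the origin.

A line that retired from $\Xi$ has, $a$ rounds later, the \emph{allowance} $c_\lambda|\Xi|\lambda^a$ along its axis. It moves by $\varsigma\beta_1$ or $\beta_2$, and stops for the rest of the round when the allowance is used up. Since $\lambda<2$, we can choose $c_\lambda$ so that ten allowances per round add up to at most $|\Xi|/4$ in the units of the retirement round. So a retired line never approaches the origin.

The plan can absorb a small displacement. If a live line starts at $(1+\zeta)\Xi+e$, add to \eqref{round} the martingale
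\begin{equation}\label{carrier}
\frac{I_t}p\Big(\frac{1-I'_t}{1-\pi}\,e_1,\ \frac{I'_t}\pi\,e_2\Big).
\end{equation}
This vanishes at the end if the line stays live. Otherwise it points along the axis on which the line retires.

\subsection{The surplus}

Consider a line that starts with $\zeta=0$, and with $\Xi$ either equal to $o$ or distributed as $\nu$. Let $M_k$ be the probability that it is live and in the core at the start of round $k$.

\begin{lm}\label{surplus}
There are $b_0,L,p_0$, independent of $\tau_1$, with the following properties.
\begin{enumerate}
\item[(a)] Suppose the schedule dooms the line independently in each round, with a small enough probability. Then $\E\mathsf s\ge cM_k$ throughout round $k$.
\item[(b)] If it is then doomed for certain in round $k$, we have $\E\mathsf s\ge-CM_ke^{-c\lambda^{2a}}$ in round $k+a$.
\item[(c)] With no schedule, $M_k\asymp\theta_0^kM_0$ for some $\theta_0\in(\vartheta,1/2]$.
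\end{enumerate}
For $k\ge1$, the probability of being live is $\Theta(M_k)$.
\end{lm}
\begin{proof}
Lemma~\ref{doubling} gives $\E[V(\Xi);\text{live}]\le CM_k$, and also $M_{k-1}\le CM_k$. These constants do not depend on $b_0$ or $L$. The last claim follows, with constants depending on $L$.

Let $\dot Z$ be the volatility of $Z$, and put $\gamma_0=\E\dot Z=\E f'$. Then $\E\dot Z^2\le\gamma_0/b_0$. The overshoot of a Gaussian beyond $b_0$ has mean $O(1/b_0)$, so $\E|Z_t|\le C\gamma_0/b_0$. The martingale $(1+Z_t)\Xi_t$ has volatility $(1+Z)\mathbf t\mathbf t^\top+\dot Z\,\Xi_t\mathbf n^\top$. Its surplus is
\[2\dot Z\,(\Xi_t\cdot\mathbf n)-Z^2-\dot Z^2|\Xi_t|^2 .\]
For large $b_0$, this has mean at least $c\gamma_0$ when $\Xi$ is in the core. It is zero otherwise.

The function $\mathsf s$ is concave. So mixing two plans by a coin gives at least the mixture of their surpluses, minus the variance rate contributed by the coin. Hence $Y_t$ has mean surplus at least $-Ce^{-c|\Xi|^2}$. For a line that is not doomed, the coin $I$ and the plan $Y_t$ together cost at most $Cp(1+|\Xi|^2)$. A line that retired $a$ rounds earlier stops with probability at most $2\exp(-c\lambda^{2a}|\Xi|^2)$, and otherwise has surplus zero.

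Now sum these bounds, using $M_{k-a}\le C^aM_k$. A nonzero $\zeta$ arises only from the core, and the subsequent $|\Xi|$ then has Gaussian tails. If the scheduled probability is $p'$, we obtain
\[\E\mathsf s\ge\big(c\gamma_0-C\gamma_0/b_0-o_L(1)-C(L)(p_0+p')\big)M_k .\]
Choose $b_0$, then $L$, then $p_0$. This proves (a), and the same estimates prove (b).

On $\{|\Xi|\le L\}$ the one-round transition density is bounded above and below. So survival probabilities from any two states there are comparable. It follows that $M_k/M_0$ is sub- and supermultiplicative up to constants, which gives $M_k\asymp\theta_0^kM_0$. Also $\E[\kappa(\Xi);\text{live}]\asymp M_k$. By \eqref{decay}, each round multiplies this quantity by a factor between $(1-4/b_0-p_0)(1-o_L(1))2^{-1-\kappa_0^2}$ and $1/2$. This proves (c).
\end{proof}

\subsection{Generations}

Put $\theta=\theta_0(1-\eps_0)\in(\vartheta,1/2)$, where $\eps_0$ is small. For a small $\eps_1$, let
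\[d_g=\lceil\eps_1\nu(\mathrm{core})\,\theta^gn\rceil,\qquad n_g=2(d_{g-1}-d_g).\]
\emph{Generation} $g\ge1$ consists of $n_g$ rows. They become live at $o$ in round $g$. Those still live are doomed in round $g+J$. Their plan is symmetric in the diagonal, so $\E\mathsf c_1=\E\mathsf c_2$, and half of them retire on each axis in expectation.

Let $m_k$ be the expected number of these rows in the core in round $k$. For $k>J$, Lemma~\ref{surplus} gives $m_k\asymp n_k\sum_{a\le J}(1-\eps_0)^{-a}$. The generations of age less than $J$ have total surplus at least $cm_k$. The older ones cost at most $Cn_k(1-\eps_0)^{-J}$, which is $O(\eps_0m_k)$ for large $J$. We fix $\eps_0$ so that
\begin{equation}\label{net}
\text{the generations have total expected surplus at least }cm_k\text{ throughout round }k.
\end{equation}
This holds for $k\le J$ as well, and $c$ does not depend on $J$. The ratio $\iota=\sup_{k>J}n_k/m_k$ tends to zero as $J\to\infty$.

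The generations $g<g_1$, for a large constant $g_1$, are created in round $0$. Take $3n_g$ rows from the core. Using two coins, send a row at $\Xi$ with equal probabilities to
\[P=2^{-g}o,\qquad(3\Xi_1-P_1,0),\qquad(0,3\Xi_2-P_2).\]
In the first case it \emph{waits}, motionless, until round $g$. In the other cases it retires. Equally many core columns retire to $(2\Xi_1,0)$ or $(0,2\Xi_2)$ by a fair coin.

All lines outside the generations $g\ge1$ form \emph{generation $0$}. Its live lines follow \eqref{round} and are doomed with probability $2\eps_0$ in each round. If $\eps_1$ is small, their surplus pays for the creation step and for the waiting rows up to round $J$. After that, the waiting rows cost $O(\iota m_k)$ and are paid for by \eqref{net}. The live part of generation $0$ decays faster than $\theta^k$. So in some round $k_1$, independent of $\tau_1$ and $g_1$, we doom all of it at a cost much smaller than \eqref{net}.

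\subsection{An efficient algorithm for Regime 1}\label{s:eff1}

\begin{pr}\label{reg1}
If $\tau_1$ is small enough, this plan is admissible in every round.
\end{pr}
\begin{proof}
By construction, rows and columns have the same final fraction $\alpha$ of positive weights. It does not depend on $\varsigma$, and $\alpha=\alpha_0+O(\delta_0)$. So $\varsigma=1+O(\delta_0)$. Let $\delta=O(\delta_0)$ be the expected fraction of rows in the core in the current round. The factor $\varsigma$ does not affect $K$ for motion along an axis. It changes the average costs by only $O(\delta_0\delta)$.

Write $\E_R,\E_C$ for averages over rows and columns. The lines not used in the creation step have the same law on both sides. Those that were used divide equally between the axes. Hence
\[\E_R\mathsf c_2+\E_C\mathsf c_1\le1-c\delta,\qquad \E_C\mathsf c_2+\E_R\mathsf c_1\le1-c\delta .\]
On either side, up to $O(\delta)$, the averages of $K_{11}$ and $|K_1|^2$ are $\alpha$. Those of $K_{22}$ and $|K_2|^2$ are $1-\alpha$. Those of $K_{12}$ and $K_1\cdot K_2$ are zero.

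The weight arrays are $K_1\beta/\sqrt\alpha$. So $\sigma=\|y\|=1+O(\delta)$, while $\ip y\xi$ and $\ip{\mathsf a-\sigma\xi}{\hat x}$ are $O(\delta)$. Solve the first equation of \eqref{adm} for $u$, which is possible because $\rho^2<1$. We get
\[\frac{\ip y\eta^2}{\sigma^2}\|u\|^2=\E_R|K_2/\sigma-e_2|^2+O(\delta^2)=\E_R\mathsf c_2+O(\delta^2).\]
Moreover $\ip y\eta^2/\sigma^2=(\E_CK_{11})^2/\E_C|K_1|^2\ge1-\E_C\mathsf c_1$. None of the constants depends on $\tau_1$. Thus $\|u\|\le1$ once $\delta_0$ is small. The second equation is treated in the same way.
\end{proof}

We follow the plans of Propositions~\ref{reg0} and \ref{reg1} up to the start of a large constant round $k_0$.

\section{Regime 2: fresh rows at every scale}\label{s:2}

We continue until the last round $k_2$ with $m_{k_2}\ge(\log\log n)^2$. Write $m=m_k$. A union bound over the whole past is no longer affordable, so the later generations must consist of fresh rows. We also need to stop tracking old lines.

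In round $k$, the generations $g\le k-J'$ are \emph{buried}, where $J'\gg J$. A buried line has \emph{age} $k-J'-g$ and stays exactly on its axis. Exactly half of each buried generation $g\ge1$ will have positive weight. The other rows that we have read are \emph{tracked}. Their number is $M\le C\theta^{-J'}m$.

The constants are chosen in the following order:
\[b_0,\ L,\ p_0,\ \eps_0,\ \mu,\ \phi,\ q,\ \Lambda_0;\quad J,\ J',\ \delta_1,\ \eps_1,\ k_1,\ \tau_1,\ k_0,\ g_1;\quad\text{the accuracy }\eps\text{ of the tables}.\]
In this section, $C$ and $c$ do not depend on $J$ or on any later constant. The constants $C_*$ may depend on all of them, but they depend on $\eps$ only where they bound the walk of Lemma~\ref{step}. We suppress the bounded factors $r$ and $\varsigma$.

\subsection{The pools}

For each $g_1\le g\le k_2$, we set aside at the very beginning a \emph{pool} of rows. They have weight zero and take no part in Regimes 0 and 1. From the end of Regime 1 onwards, $v$ and $\sum_jy_j$ stay fixed, and $y/\sqrt n$ moves by at most $C$ current units per round. Fix $q>1$ with $2q^4\theta<1$.

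At the end of each round $k$ with $k_0-1\le k\le g-2$, every row in pool $g$ is \emph{tested}. The rest of the algorithm learns only whether it passed. The tests are rejection sampling.
\begin{itemize}
\item Let $s_k=\Lambda_0q^{g-2-k}$, in current units. Suppose that, given the past, the slack $w$ is $N(0,\Sigma)$. The row passes with probability $\exp(-\frac12w^2(s_k^{-2}-\Sigma^{-1})_+)$.
\item The first test is different. It gives $A_i$ the mean $c'\one$ whose slack is zero. It adds $\one\one^\top/n$ to the precision matrix, and adds $s_k^{-2}$ to the precision of the slack. The density ratio is bounded, so the pass probability is at least a constant independent of $g$ and $g_1$.
\end{itemize}
We keep $\lceil n_g(2q^2)^{g-2-k}\rceil$ of the rows that pass, and \emph{discard} all the others. The $n_g$ rows left after the last test become generation $g$. Discarded rows are read and retired with positive slack, as if from $o$. Those discarded at the first test join generation $0$. Those discarded later, at the end of round $k$, are buried together with generation $k+1$.

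For Section~\ref{s:3} we also run a \emph{final pool}. It is treated like pool $k_2-J'$, except that $d_{k_2-J'}$ of its last survivors stay unread and the others are discarded. Since $2q^2\theta<1$, its initial size is at most $n^{1-c_0}$ for some $c_0>0$. All pools together have size $o_{g_1}(1)n$.

\begin{lm}\label{pool}
Given what the algorithm has seen, the surviving rows $(A_i,B_i)$ are independent and Gaussian. Restricted to $\one^\perp$, each is centred, has covariance at most the standard one, and has density at most $C$ times the standard one. Given also its current slack, the restriction of $A_i$ has covariance between $cI$ and $I$.

With probability $1-O(1/m)$ per round, enough rows pass. The pools then hold at most $C\iota m$ rows, whose squared slacks sum to at most $C\iota m$.
\end{lm}
\begin{proof}
Each test multiplies the density by a Gaussian factor. Let $y^{(j)}$ be the weight vector at test $j$, and $y$ the current one. Lift $a\in\one^\perp$ to the hyperplane $y^\perp$ by subtracting $(a\cdot y/\one\cdot y)\one$. Since $\one\cdot y^{(j)}=\one\cdot y$, the precision form at the lifted point is at most
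\[|a|^2+2n\Big(\frac{a\cdot y}{\one\cdot y}\Big)^2+\sum_j\frac{(a\cdot(y^{(j)}-y))^2}{n\,s_j^2},\]
with term $j$ measured in the units of test $j$. The part after $|a|^2$ has trace at most $C+C\sum_js_j^{-2}\le C$. This bounds the precision on $\one^\perp$, both with and without conditioning on the slack. The law of $B_i$ given $A_i$ is unchanged. This proves the first paragraph.

Before test $k$ the slack has standard deviation at most $2s_{k-1}+C\le2q^{3/2}s_k$, for large $\Lambda_0$. So a row passes with probability at least $1/(2q^{3/2})$. The remaining claims follow from Chebyshev's inequality and $2q^4\theta<1$.
\end{proof}

\begin{lm}\label{window}
Consider a statement about the rows of generations $g+1,\dots,g+J'+1$ and their discards, restricted to $\one^\perp$. It may involve the earlier generations with their final axes, and a further choice among $e^{O(m_g)}$ options. Suppose it holds overwhelmingly, for each fixed choice, when these rows are independent standard rows. Then it holds during the algorithm with probability at least $1-e^{-m_g}$. Waiting rows may be included.
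\end{lm}
\begin{proof}
If $g<g_1$, then $m_g\asymp n$. Take a union bound over all ways of assigning roles and axes to the lines. Otherwise, condition on everything seen up to the start of round $g$. The later rows are among $O(m_g)$ survivors, and Lemma~\ref{pool} bounds their joint density by $e^{O(m_g)}$. Only $O(m_g)$ earlier rows still have an undetermined axis. Take a union bound over the roles of the former and the axes of the latter.
\end{proof}

We use Lemma~\ref{window} whenever we apply Lemma~\ref{gauss} or Lemma~\ref{step} below.

\subsection{The buried lines}

Let $T$ be the set of columns of positive weight, which is now fixed. Let $b_i$ be the projection of row $B_i$ on $\one^\perp$. Let $S_g$ be the set of rows of positive weight in generations $0,\dots,g$. Define
\[Y_g=\{c\in\R^T\cap\one^\perp:A_{S_g}c=0\},\qquad E_g=\{c\in\R^T\cap\one^\perp:B_{S_g}c=0\}.\]
We arrange that $|T|-|S_0|-1=d_0$, so both spaces have dimension $d_g$. Write $Y,E$ for the spaces with $g=k-J'$.

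A \emph{move} adds some $c\in Y$ to $y/\sqrt n$. It also changes the tracked weights so that $\sum_i\Delta x_ib_i$ is orthogonal to $E$. This vector is then cancelled, uniquely, by changing $v'$ and the positive $x$-side coordinates of the buried lines. A move with \emph{forcing} $b$ is defined in the same way, with $b+\sum_i\Delta x_ib_i$ in place of the sum.

Every coordinate has an allowance. A coordinate with allowance zero is \emph{pinned}.
\begin{itemize}
\item A live row with $|\Xi|\le L$ has allowance $\mu$ in both coordinates. If $|\Xi|>L$, its larger coordinate has allowance $\mu$ and its smaller one is pinned.
\item Waiting rows are pinned, and so is the zero coordinate of a retired line.
\item For a buried line we use the lower bound $c_\lambda\kappa_0\lambda^{k-g-J}$ on its allowance, or $c_\lambda\kappa_0\lambda^{k-k_1}$ if $g=0$.
\end{itemize}
We choose $\mu$ so that, for displacements of at most two allowances, \eqref{carrier} changes the total costs by much less than \eqref{net}, and moves a retiring line by at most $|\Xi|/8$. We also take $\mu$ much smaller than every coordinate on $\{\Xi\in\Gamma:|\Xi|\le L\}$.

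Give tracked rows age zero. Summing over the unpinned coordinates, put
\[\|\Delta\|_*^2=\sum_\ell\chi^{\mathrm{age}(\ell)}(\Delta_\ell/\mathrm{allowance}_\ell)^2 .\]
A set $F$ of coordinates is \emph{light} if $\sum_{\ell\in F}\chi^{\mathrm{age}(\ell)}\le\phi m$. There are $O(m\theta^{-a})$ coordinates of age $a$. So the number of light sets is at most $e^{\phi m}\prod_\ell(1+\exp(-\chi^{\mathrm{age}(\ell)}))=e^{O(m)}$.

Let $W$ map $b$ to the buried changes that cancel $P_{E^\perp}b$, weighted as in $\|\cdot\|_*$. Put $\omega=C\lambda^{-2(J'-J)}\theta^{-J'}$ for a large $C$. It tends to zero as $J'\to\infty$.

We first show that the two kernels are almost orthogonal, in spite of the correlation.

\begin{lm}\label{orth}
For every $\delta>0$ there is $\delta'>0$ such that the following holds with high probability. For all $S,T$ with $|S|\ge cn$ and $0\le|T|-|S|\le\delta'n$, the product of the projections on $\ker A_{ST}$ and $\ker B_{ST}$ has $O(1)$ singular values above $\delta$.
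\end{lm}
\begin{proof}
Fix $S,T$, and let $Y=\ker A_{ST}$. Choose $\delta'\ll t\ll\delta^2$. The quarter-circle law and Gaussian concentration show that $B_{ST}$ has $tn$ singular values below $Ct\sqrt n$, with probability $1-e^{-\Omega(n^2)}$. The same is then true of its restriction to $Y^\perp$. Let $U$ be the corresponding left singular space of this restriction.

Given $A$, the restriction of $B_{ST}$ to $Y$ is $\sqrt{1-\rho^2}$ times a standard Gaussian matrix, independent of $U$. As in Lemma~\ref{gauss}(a), overwhelmingly at scale $n$, all but $O(1)$ singular values of $P_UB_{ST}|_Y$ exceed $c\sqrt{tn}$. For $e\in\ker B_{ST}$ we have
\[|P_UB_{ST}P_Ye|=|P_UB_{ST}P_{Y^\perp}e|\le Ct\sqrt n\,|e|.\]
So $|P_Ye|\le C\sqrt t\,|e|$ on a subspace of bounded codimension. Take a union bound over $S$ and $T$.
\end{proof}

\begin{lm}\label{buried}
With probability $1-o(1)$, the following hold in all rounds $k_0\le k\le k_2$.
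\begin{enumerate}
\item[(a)] There is $O\subset E^\perp$ with $\dim O\le\phi m$, $\|WP_{O^\perp}\|_F^2\le\omega m/M$ and $\|WP_{O^\perp}\|^2\le1/m$.
\item[(b)] On a subspace of bounded codimension in $Y\cap O^\perp$, we have $|P_Ec|\le\delta_1|c|$ and $|Wc|\le\delta_1|c|/\sqrt m$.
\item[(c)] For each small $c_1>0$, there is $O'\subset O$ of dimension at most $C_*\log(1/c_1)$ such that $\det(I+P_{O'^\perp}W^\top WP_{O'^\perp})\le n^{c_1}$.
\item[(d)] The weighted change of the buried $y$-side coordinates is $(W'+W'')c$, where $\|W'\|^2\le\omega m$ and $\|W''\|_F^2\le C_*m$.
\item[(e)] The buried rows of $A$ with positive weight, restricted to $\R^T\cap\one^\perp$, have least singular value at least $n^{-C_*}$.
\end{enumerate}
The subspaces depend only on the buried lines.
\end{lm}
\begin{proof}
Consider the vectors $b_i$ for $i\in S_g$, and $\sqrt nP_{\one^\perp}e_j$ for $j\notin T$. Let $\mathsf R$ be the least-squares coefficient map for these vectors, with the coefficients of generation $j$ multiplied by $\vartheta^{(g-j)/2}$. We may restrict it to the generations from any fixed one onwards. We track $\log\det(I+Q\mathsf R\mathsf R^\top)$, for a large constant $Q$.

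Suppose one more generation is buried. Let its vectors $b_i$ of positive weight be the columns of $G$, and put $H=(P_{E_g}G)^+$. The new map has blocks $\sqrt\vartheta(\mathsf R-\mathsf RGH)$ and $H$. Since $\mathsf R$ vanishes on $E_g$, we have $\mathsf RH^\top=0$, and $\mathsf RG$ is independent of $H$. Lemma~\ref{gauss}(b) gives $\|H\|_F^2\le\theta^{-1}-1+o(1)$ and $\|H\|^2\le C_*/m_g$.

Put $\Pi=Q\mathsf R^\top(I+Q\mathsf R\mathsf R^\top)^{-1}\mathsf R$, so $\|\Pi\|\le1$. By Fischer's inequality and the concavity of $\log\det$, the tracked quantity increases by at most
\[Q\|H\|_F^2+\vartheta\|\Pi^{1/2}GH\|_F^2-(1-\vartheta)\tr\Pi .\]
Lemma~\ref{gauss}(c) gives $\|\Pi^{1/2}GH\|_F\le\sqrt{\tr\Pi}\,\|H\|_F+C_*$. Since $\vartheta<\theta$, the last two terms total at most $C_*$. Choosing $Q\ge C_*$, the increase is at most $5Q$.

Generation $0$ has least singular value $\Omega(\sqrt n)$, by Lemma~\ref{gauss}(b) and a union bound over $S_0,T$. So its initial contribution is $Q$ times a constant independent of $k_0$ and $g_1$. This constant, and the different allowance of generation $0$, are absorbed below by taking $k_0$ large.

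Divide the buried generations into blocks, block $i$ consisting of the ages in $[2^i-1,2^{i+1}-1)$. For block $i$ we have shown that $\log\det(I+Q\mathsf R_i\mathsf R_i^\top)\le12Q2^i$. Let $\varpi=\chi/(\lambda^2\vartheta)<1$. At most $C_*$ eigenvalues of $Q\mathsf R_i\mathsf R_i^\top$ exceed $\varpi^{-2^{i-1}}$. The others sum to at most $24Q2^i\varpi^{-2^{i-1}}$. Therefore, after its $C_*$ top singular directions are removed, block $W_i$ of $W$ has squared Frobenius norm at most
\[f_i=C\lambda^{-2(J'-J)}\,2^i\varpi^{2^{i-1}} .\]
Remove $\lfloor2^{-i-2}\phi m\rfloor$ more directions. The squared operator norm is then at most $2^{i+2}f_i/(\phi m)$. Let $O$ be the span of all removed directions. There are $O(\log\log n)=o(m)$ blocks, so (a) follows.

For (b), apply Lemma~\ref{orth} to $(S_{g_*},T)$, where $g_*$ is a large constant and $k_0\gg g_*$. It bounds $|P_{E_{g_*}}c|$, and $E\subset E_{g_*}$. A block whose generations are all later than $g_*$ has its row space in $E_{g_*}$. The other blocks have negligible $2^if_i$.

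For (c), let $O'$ be spanned by the $C_*$ top directions of each block with $2^i\ge c_1(\log n)/(50Q)$. These blocks contribute at most $\sum f_i\le1$ to the log-determinant, which is subadditive. The other blocks contribute at most $c_1(\log n)/2$.

For (d), apply Lemma~\ref{gauss}(a) to generation $g$ and its discards on $Y_{g-1}\supset Y$. This splits their matrix into a part of squared norm at most $Cn_g$ and a part of squared Frobenius norm at most $C_*n_g$. For generation $0$, use $\|A\|\le3\sqrt n$. The weighted sums converge because $\chi/\lambda^2<\theta$. Finally, the determinant argument applies equally to $A$, and gives (e).
\end{proof}

\subsection{Linear corrections}

For a light set $F$, let $Y_F\subset Y$ be the subspace that fixes the buried $y$-side coordinates in $F$. Let $E_F$ be the span of $E$, $O$ and the rows of $W$ indexed by $F$.

\begin{lm}\label{repair}
At the end of a round, the following hold with probability $1-O(1/m)$.
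\begin{enumerate}
\item[(a)] Let $F$ be light. Prescribe changes $e$ for the tracked coordinates that are pinned or in $F$, and prescribe a forcing $b$. There is a move $\Delta$, linear in $(e,b)$, that makes these changes, fixes the buried coordinates in $F$, and satisfies
\[\|\Delta\|_*+\sqrt m\,|c|\le C_*(|e|+|b|/\sqrt m).\]
If $e=0$ and $b$ is standard Gaussian, then $\E\|\Delta\|_*^2\le C$.
\item[(b)] Suppose the tracked positions differ from given targets by $e$, where $|e|^2\le m/C_*$. Then one can compute a move with $|c|\le1$ that brings every tracked coordinate within its allowance of its target, and changes every buried coordinate by at most its allowance.
\end{enumerate}
\end{lm}
\begin{proof}
Both $\dim Y$ and $\dim E$ equal half the size of the tracked generations, up to $O(\iota m)$. In these generations, $\Theta(m)$ rows have no pinned coordinate. By symmetry and Lemma~\ref{track}, the other rows are pinned almost equally often on the two sides. So, for small $\phi$ and $\iota$, each side has $\Theta(m)$ more unknowns than equations.

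On the $y$-side, apply the pseudoinverse of the constrained rows restricted to $Y_F$. On the $x$-side, apply the pseudoinverse $G^+$ of the matrix whose columns are the unconstrained vectors $P_{E_F}b_i$. The first bound follows from Lemmas~\ref{gauss} and \ref{buried}(a,d).

For the second bound, note that $\sum\mathrm{allowance}^{-2}\le Cm$ over the tracked unpinned coordinates. Indeed, at most $Cm\theta^{-a}$ rows retired $a$ rounds ago, and $\lambda^2\theta>1$. So the tracked rows contribute at most $C$, by Lemma~\ref{gauss}(b). The components of the $b_i$ outside $E_F$ are independent of $G$, and $\|G^+\|_F^2\le CM/m$. By Lemma~\ref{gauss}(c), the buried lines contribute at most $C\omega+o(1)$.

For (b), let $D_t=te+\Delta_t$ for $0\le t\le1$. Let $F$ be the set of coordinates of $D_t$ that have reached their allowance. Choose $d\Delta_t/dt$ by (a) so that $D_t$ stays constant on $F$ and on the pinned coordinates. Then $\|D_t\|_*^2\le C_*|e|^2<\phi m$. So $F$ remains light, and $\Delta_1$ is the required move.
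\end{proof}

\subsection{An efficient algorithm for Regime 2}

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\textbf{A round of Regime 2}
\begin{enumerate}
\item \emph{Walk.} The tracked rows follow their plans, including \eqref{carrier}. A buried coordinate is frozen for the rest of this step once it has used half its allowance.
\item \emph{Repair.} Apply Lemma~\ref{repair}(b), with the planned end positions as targets. Before doing so, switch the targets of a few rows in the generation about to be buried, so that exactly half of it has positive weight.
\item \emph{Recruit.} Test the pools. Move the next generation to $o$ and the discarded rows to $(0,1)$. Change every other coordinate of the lines already read by at most its allowance. Omit this step in round $k_2$.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{pr}\label{reg2}
With probability $1-o(1)$, all rounds up to $k_2$ can be carried out, in polynomial time. We may in addition \emph{forbid} any given $O(n/\log^3n)$ lines, keeping their weights zero and their original slacks above $\log n$.
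\end{pr}
\begin{proof}
\emph{Initialization.} Run Regimes 0 and 1 on a square subgame that omits the pools and the forbidden lines. Then make the first test. The other omitted lines and the discarded rows join generation $0$. Their target slack is $1$ in the original units, or $2\log n$ if they are forbidden. Adjust a fraction $o_{g_1}(1)+o_\eps(1)$ of the targets so that the sizes $n_g$ and $d_g$ are exact. The total squared error is $(o_{g_1}(1)+o_\eps(1))n$.

The proof of Lemma~\ref{repair}(b) now applies with no buried lines. On each side we invert a submatrix of $A$ or $B$, restricted to $\one^\perp$, with $\Theta(m_{k_0})$ more unknowns than equations. A union bound covers all such submatrices. The tolerated error does not depend on $g_1$ or $\eps$, so the repair succeeds.

\emph{The walk.} Let $F$ be the frozen set, and suppose it is light. Let $Y'$ consist of the vectors in $Y_F$ that satisfy Lemma~\ref{buried}(b) and are orthogonal to $E_F\cap E^\perp$. Restrict the tracked rows of $A$ to $Y'$, and those of $B$ to $E_F$. In bases of principal vectors for these two spaces, we get matrices as in Lemma~\ref{step} with $|\rho_j|\le\delta_1$. We pad the first matrix with dummy columns on which $y=0$.

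By \eqref{net} and symmetry, the tracked rows satisfy
\[\sum\mathsf c_2\le\dim Y'-cm,\qquad\sum\mathsf c_1\le M-\dim E_F-cm.\]
Here waiting and discarded rows cause a loss $O(\iota m)$, and the freezing causes a loss $O(\phi m)$. As in Lemma~\ref{track}, the same inequalities hold for the tabulated values at all but a small set of times.

Take $x=K_1\beta$ and $y_j=\sqrt{m/\dim Y'}\,\eta_j$. We require $\mathsf a=-K_2\beta$ and $\mathsf b=0$. If $\varrho=0$, then \eqref{adm} gives
\[\|u\|^2=\frac{\sum\mathsf c_2}{\dim Y'},\qquad \|u'\|^2=\frac{\|x\|^2\dim E_F}{m\ip x\eta^2}\le\frac{\dim E_F}{M-\sum\mathsf c_1}.\]
Both are bounded away from one, so they remain below one for small $\delta_1$. Apply Lemma~\ref{step}, and project the weight increment so that $\sum\Delta x_ib_i$ is exactly orthogonal to $E_F$. By Lemma~\ref{gauss}(b), the projection multiplies the error by a constant independent of $\eps$. The proof of Lemma~\ref{track} bounds the final squared error by $o_\eps(1)m$. It also shows that $y/\sqrt n$ moves by at most $C$.

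It remains to check that $F$ stays light. Per unit time, the increment $c$ has mean square $1$ and covariance $O(1/m)$. So Lemma~\ref{buried}(d) bounds the buried $y$-side variance by $2\omega m+O(1)$.

The increment $\Delta x$ has mean square at most $CM$ and bounded covariance. Let $Z=P_{E^\perp}Y'$, which is orthogonal to $E_F$. On $Z$, the map $W$ has norm at most $2\delta_1/\sqrt m$. By Lemma~\ref{gauss}(a), the components of the $b_i$ in $Z$ contribute a variance at most $C\delta_1^2M^2/m+O(1)\le\omega m$. Their components orthogonal to $E_F+Z\supset Y'$ are independent of the two matrices that determine the step. By Lemmas~\ref{gauss}(c) and \ref{buried}(a), they contribute at most $C\omega m$.

Thus the weighted buried changes form a martingale with total variance at most $C\omega m$ and bounded covariation rate. With probability $1-O(1/m)$, its squared norm stays below $2C\omega m<\phi m/4$. So $F$ stays light. Steps have length at most $1/n$, so with high probability no coordinate overshoots its allowance.

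\emph{The repair.} By Lemma~\ref{track}, only $o_\eps(1)m$ targets need to be switched. We choose them among rows at bounded positions. For small $\eps$, Lemma~\ref{repair}(b) applies.

\emph{Recruiting on the $y$-side.} Let $\mathcal K$ be the symmetric convex set of those $c\in Y$, with $|c|\le1$, that respect all allowances. It lies in the subspace fixing the pinned slacks, which has dimension $\Theta(m)$. On this subspace, the remaining constraints, divided by their allowances, have squared norms summing to at most $Cm^2$. This follows from Lemmas~\ref{gauss}(c) and \ref{buried}(d).

By \v Sid\'ak's inequality, an $N(0,I/m)$ vector satisfies these constraints with probability at least $e^{-Cm}$. So $\mathcal K$ has volume radius at least $c$. By Urysohn's inequality, its Gaussian width $w$ is at least $c\sqrt m$. Gordon's inequality says that a standard Gaussian matrix with $P$ rows maps $\mathcal K$ onto a set containing the ball of radius $w-\sqrt P-t$, with probability at least $1-e^{-t^2/2}$.

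Apply this to all $P\le C\iota m$ pool rows, before the test. Their density costs a factor $C^P$, which is harmless for small $\iota$. The required changes of slack have norm at most $C\sqrt{\iota m}$. So a suitable move exists. We find one by a linear program that involves only the rows already read. Nothing further is learned about the survivors.

\emph{Recruiting on the $x$-side.} Giving the new rows their weight creates a centred Gaussian forcing, with covariance at most $\sigma^2I$, where $\sigma^2=C\iota m$. Let $\mathcal K'$ be the symmetric convex set of forcings that can be absorbed within half the allowances.

Feed in a Brownian forcing of variance $\sigma^2$. Absorb it by Lemma~\ref{repair}(a), freezing each coordinate at half its allowance. Then $\E\sup\|\Delta\|_*^2\le C\iota m$. So the frozen set stays light with probability at least $1/2$, and $\mathcal K'$ has $N(0,\sigma^2I)$-measure at least $1/2$. By the same lemma, $\mathcal K'$ contains a ball of radius $\sqrt m/C_*$. Applying the freezing argument of Lemma~\ref{repair}(b) to the forcing $tb$ improves this radius to $m/C_*$.

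Gaussian concentration now shows that $\frac32\mathcal K'$ has measure $1-e^{-\Omega(m)}$. By Anderson's inequality, the same bound holds for the actual forcing. A linear program finds the move.

Each round fails with probability $O(1/m_k)$, and $\sum_{k\le k_2}1/m_k=o(1)$.
\end{proof}

\section{Closing the last gap via sprinkling}\label{s:3}

Only $m=m_{k_2}\asymp(\log\log n)^2$ rows remain undecided. We first solve the remaining equations with a small probability over the game, and then amplify that probability.

\subsection{A small chance of an exact equilibrium}

Fix a small $c_1>0$, and let $h=O(\log(1/c_1))$ bound $\dim O'$ in Lemma~\ref{buried}(c). Set aside $h+1$ \emph{hidden rows} and $h$ \emph{hidden columns}, which all three regimes ignore. These lines and the final pool are \emph{private}.

A \emph{run} forbids a random set of $n/\log^3n$ rows and as many columns, outside the pools and the private lines. It also forbids any lines given in advance. It carries out the three regimes and then tries to finish as described below. Call the game \emph{good} if, with probability at least $n^{-C_*}$, a run outputs an exact equilibrium with the following properties:
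\begin{itemize}
\item the forbidden lines have slack at least $\log n$, and the private lines have total weight at most $1$;
\item $v,v'=O(1)$ and $|x|,|y|=O(\sqrt n)$;
\item each of $x,y$ has $\Omega(n)$ entries of size $\Omega(1)$.
\end{itemize}

\begin{pr}\label{good}
Let $c_2>0$, and take $c_1$ small enough. With probability $1-o(1)$ over the cells outside the private lines, the game is good with conditional probability at least $n^{-c_2}$.
\end{pr}
\begin{proof}
Condition on a history in which Proposition~\ref{reg2} succeeded. Let $d=\dim Y=\dim E$. We give all tracked rows weight zero, and put the $d$ unread rows and the hidden lines in the supports. Note that $e^{-\poly(m)}=n^{-o(1)}$.

\emph{Step 1: the $y$-side.} By Lemma~\ref{repair}(a), raise the pinned slacks of the tracked rows by $1/m$. The unread rows have centred Gaussian slacks of bounded variance. With probability $e^{-\poly(m)}$, each is within $m^{-10}$ standard deviations of zero.

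A $d\times d$ Gaussian matrix with independent rows, arbitrary mean and row covariances at least $cI$ has least singular value at least $1/m$, with probability $1-o(1)$ \cite{SST}. By Lemma~\ref{pool}, this applies to the unread rows on $Y$, given their slacks. A move with $|c|\le m^{-8}$ then makes their slacks zero and keeps all positive coordinates positive.

Now read $A$ on the hidden columns, outside the hidden rows. Give these columns weight $n^{-C_*}$, for a large $C_*$. Restore the zero slacks using Lemma~\ref{buried}(e) and the singular value bound just obtained.

\emph{Step 2: the $x$-side.} Let $b^*=\sum x_ib_i$, summed over the tracked rows. We need weights for the $d+h+1$ new rows such that $b=\sum_{\rm new}x_ib_i-b^*$ is orthogonal to $E$ and can be cancelled within the allowances.

Let $H$ be the span of $E$, $O$ and the rows of $W$ with $\chi^{\rm age}<m^7$. Then $\dim H\le\poly(m)$. By Lemma~\ref{gauss}(c), we may include in the conditioning that $|P_Hb^*|\le\poly(m)$ and $|WP_{H^\perp}b^*|\le m$. Each new $b_i$ is a mean plus independent isotropic Gaussian noise of variance at least $1-\rho^2$. By Lemma~\ref{pool}, with conditional probability bounded below, the means have norm at most $\poly(m)$ on $H$, and every $|WP_{H^\perp}b_i|\le m$.

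First expose the components in $E+O'$, a space of dimension at most $d+h$. With probability $e^{-\poly(m)}$, the weights $x=\one$ give $|P_{E+O'}b|\le m^{-2}$. Independently, the matrix of the new rows, acting on weight vectors orthogonal to $\one$, has least singular value at least $1/m$ with probability $1-o(1)$. So some $x$ with $|x-\one|\le1/m$ makes $P_{E+O'}b$ exactly zero.

Next expose the other components in $H$. Given $x$, the vector $P_Hb$ is Gaussian, with mean and variance at most $\poly(m)$ and variance bounded below. By Lemma~\ref{buried}(c), the set of such vectors $f$ with $|f|\le1$ and $|Wf|\le1/2$ has volume at least $e^{-\poly(m)}n^{-c_1/2}$. So $|WP_Hb|\le1/2$ with probability at least $n^{-c_1/2-o(1)}$.

The remaining term $WP_{H^\perp}b$ has norm at most $m^3$. It vanishes on the coordinates with $\chi^{\rm age}<m^7$, so it uses less than half of each allowance. Thus $b$ can be cancelled.

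All equilibrium conditions now hold, except that the $2h+1$ hidden lines need slack zero. Every coordinate that should be positive is at least $n^{-C_*}$. The listed properties hold because the positions have hardly moved since Regime 1.

\emph{Step 3: the hidden lines.} Write
\[A=\sqrt{|\rho|}\,G_0+\sqrt{1-|\rho|}\,G_1,\qquad B=-\sqrt{|\rho|}\,G_0+\sqrt{1-|\rho|}\,G_2,\]
with independent standard Gaussian matrices. Let $\mathcal G$ consist of $G_1$ on the hidden rows and $G_2$ on the hidden columns. No run has used $\mathcal G$ so far.

The vector $y$ is independent of the hidden rows, and $x$ is independent of the hidden columns. So the part of each hidden slack not due to $\mathcal G$ is at most $C\sqrt{c_1\log n}$, except with probability $n^{-2c_1}$. Call a run \emph{ready} if these bounds hold and Steps 1 and 2 succeed.

For most values of the non-private cells, Proposition~\ref{reg2} succeeds with conditional probability at least $1/2$. A run is then ready with probability at least $2n^{-c_1}$. Hence, with probability at least $n^{-c_1}$ over the private data other than $\mathcal G$, a fraction at least $n^{-c_1}$ of the random seeds gives a ready run. Fix such data.

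For a ready run, consider changes of $y$ on its support that have sum zero and keep the non-hidden support rows tied with each other. There are $|T|+h$ columns and $|T|-1$ such rows. So these changes form a space of dimension at least $h+1$. The corresponding space for $x$ has dimension at least $h$. These spaces are orthogonal to $\one$, and $x,y$ have correlation $\Omega(1)$ with $\one$. So $\mathcal G$ has covariance $\Omega(1)$ on them, even given the hidden slacks.

With conditional probability at least $1/2$, the maps from these spaces to the hidden slacks therefore have right inverses of norm at most $n$. If also every hidden slack is at most $t=n^{-C'}$ in absolute value, for a large $C'$, two linear solves give an exact equilibrium. Call this event a \emph{hit}. Over $\mathcal G$, a ready run is a hit with probability at least $t^{2h+1}n^{-Chc_1}$.

Take two independent ready runs. Except with probability $e^{-\sqrt n}$, the second forbids $\Omega(n/\log^3n)$ rows, and as many columns, on which the first has weight $\Omega(1)$. Then their vectors $x$ make an angle at least $\log^{-2}n$, and so do their vectors $y$. In that case both are hits with probability at most $t^{2(2h+1)}n^{o(1)}$.

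Apply the Paley--Zygmund inequality to the fraction of ready runs that are hits. With probability at least $n^{-3Chc_1}$ over $\mathcal G$, this fraction is at least $n^{-C_*}$. Since $hc_1\to0$ as $c_1\to0$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Choose $n^{c_0/2}$ disjoint \emph{groups} of private lines, and put $c_2=c_0/10$. The groups contain $O(n^{1-c_0/2})$ lines in all. For every cell in a private line, form a \emph{copy}: half the cell plus $\sqrt3/2$ times an independent cell.

Each group works on its own version of the game. It replaces the lines of all other groups by their copies, and forbids those lines. Where its own lines cross those of another group, it uses fresh independent cells. Each version is again a covariant game. We make $n^{C_*+1}$ runs for every group, test every output in the true game, and return one that passes.

Let $f$ be the indicator that a given group's version is good. Regard it as a function of the group's private cells $X$, with everything else fixed. By Proposition~\ref{good}, $\E f\ge n^{-c_2}$ with probability $1-o(1)$. Let $X'$ be the copy of $X$, making dummy copies of the fresh cells. Reverse hypercontractivity \cite{Borell,MORSS}, for correlation $1/2$ and exponents $1/2$, states that
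\[\E f(X)g(X')\ge(\E\sqrt f)^2(\E\sqrt g)^2\qquad\text{for all }f,g\ge0.\]
Let $g$ be the indicator of $\E[f\mid X']\le n^{-3c_2}$. The inequality gives $\E g\le n^{-c_2}$.

Now condition on all copies and all non-private cells. With probability $1-o(1)$, at least half the groups have conditional probability at least $n^{-3c_2}$ of being good. These events are conditionally independent, since they depend on disjoint sets of cells. There are $n^{5c_2}$ groups. So, with probability $1-o(1)$, some group is good and one of its runs succeeds.

It remains to check that its output is an equilibrium of the true game. Only the lines of other groups could be profitable deviations. Such a line equals half its copy plus Gaussian noise that is independent of the run. The copy has slack at least $\log n$. The noise contributes a Gaussian of bounded variance to the payoff. The crossing cells contribute $o(1)$, because the private lines have total weight at most one. So the true slack is positive except with probability $e^{-\Omega(\log^2n)}$. A union bound over all lines and runs completes the proof. \qed

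\section{Conclusion}

At every fixed correlation, an exact Nash equilibrium of a Gaussian random game can be found in polynomial time with high probability. For negative correlation the algorithm uses neither convexity nor small supports. Three questions remain. Can the failure probability be made small enough to give polynomial expected time, as in \cite{CLVZ}? Can the exponent be made independent of $\rho$? And is every zero-sum game solvable in polynomial time after a small independent Gaussian perturbation of both payoff matrices?

\begin{thebibliography}{99}\small

\bibitem{BVV} I. B\'ar\'any, S. Vempala and A. Vetta, ``Nash equilibria in random games'', \emph{Random Structures and Algorithms}, {\bf 31}, pp391--405, 2007.

\bibitem{Berg} J. Berg, ``Statistical mechanics of random two-player games'', \emph{Physical Review E}, {\bf 61}, pp2327--2339, 2000.

\bibitem{Bol} E. Bolthausen, ``An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model'', \emph{Communications in Mathematical Physics}, {\bf 325}, pp333--366, 2014.

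\bibitem{BBHR} S. Boodaghians, J. Brakensiek, S. Hopkins and A. Rubinstein, ``Smoothed complexity of 2-player Nash equilibria'', \emph{Proceedings of FOCS}, 2020.

\bibitem{Borell} C. Borell, ``Positivity improving operators and hypercontractivity'', \emph{Mathematische Zeitschrift}, {\bf 180}, pp225--234, 1982.

\bibitem{BCQ} R. Buckdahn, P. Cardaliaguet and M. Quincampoix, ``A representation formula for the mean curvature motion'', \emph{SIAM Journal on Mathematical Analysis}, {\bf 33}, pp827--846, 2001.

\bibitem{CDT} X. Chen, X. Deng and S. Teng, ``Settling the complexity of computing two-player Nash equilibria'', \emph{Journal of the ACM}, {\bf 56(3)}, 2009.

\bibitem{CDP} B. Codenotti, S. De Rossi and M. Pagan, ``An experimental analysis of Lemke--Howson algorithm'', arXiv:0811.3247, 2008.

\bibitem{CLVZ} A. Collevecchio, G. Lugosi, A. Vetta and R.-R. Zhang, ``Finding a Nash equilibrium of a random win-lose game in expected polynomial time'', arXiv:2510.12846, 2025.

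\bibitem{DGP} C. Daskalakis, P. Goldberg and C. Papadimitriou, ``The complexity of computing a Nash equilibrium'', \emph{SIAM Journal on Computing}, {\bf 39}, pp195--259, 2009.

\bibitem{EH} K. Ecker and G. Huisken, ``Mean curvature evolution of entire graphs'', \emph{Annals of Mathematics}, {\bf 130}, pp453--471, 1989.

\bibitem{GB} C. Gerbelot and R. Berthier, ``Graph-based approximate message passing iterations'', \emph{Information and Inference}, {\bf 12}, 2023.

\bibitem{HMT} N. Halko, P. Martinsson and J. Tropp, ``Finding structure with randomness'', \emph{SIAM Review}, {\bf 53}, pp217--288, 2011.

\bibitem{HSS} B. Huang, M. Sellke and N. Sun, ``Algorithmic threshold for high-dimensional projection pursuit I: general theory'', arXiv:2608.29416, 2026.

\bibitem{KR} J. Kim and J. Roche, ``Covering cubes by random half cubes, with applications to binary neural networks'', \emph{Journal of Computer and System Sciences}, {\bf 56}, pp223--252, 1998.

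\bibitem{LSU} O. Ladyzhenskaya, V. Solonnikov and N. Ural'tseva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, American Mathematical Society, 1968.

\bibitem{LM} S. Lovett and R. Meka, ``Constructive discrepancy minimization by walking on the edges'', \emph{SIAM Journal on Computing}, {\bf 44}, pp1573--1582, 2015.

\bibitem{MB} A. McLennan and J. Berg, ``Asymptotic expected number of Nash equilibria of two-player normal form games'', \emph{Games and Economic Behavior}, {\bf 51}, pp264--295, 2005.

\bibitem{Mon} A. Montanari, ``Optimization of the Sherrington--Kirkpatrick Hamiltonian'', \emph{Proceedings of FOCS}, 2019.

\bibitem{MS} A. Montanari and E. Subag, ``On Smale's 17th problem over the reals'', arXiv:2405.01735, 2024.

\bibitem{MORSS} E. Mossel, R. O'Donnell, O. Regev, J. Steif and B. Sudakov, ``Non-interactive correlation distillation, inhomogeneous Markov chains, and the reverse Bonami--Beckner inequality'', \emph{Israel Journal of Mathematics}, {\bf 154}, pp299--336, 2006.

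\bibitem{GAMUT} E. Nudelman, J. Wortman, Y. Shoham and K. Leyton-Brown, ``Run the GAMUT: a comprehensive approach to evaluating game-theoretic algorithms'', \emph{Proceedings of AAMAS}, 2004.

\bibitem{PNS} R. Porter, E. Nudelman and Y. Shoham, ``Simple search methods for finding a Nash equilibrium'', \emph{Games and Economic Behavior}, {\bf 63}, pp642--662, 2008.

\bibitem{RS} Y. Rinott and M. Scarsini, ``On the number of pure strategy Nash equilibria in random games'', \emph{Games and Economic Behavior}, {\bf 33}, pp274--293, 2000.

\bibitem{SST} A. Sankar, D. Spielman and S. Teng, ``Smoothed analysis of the condition numbers and growth factors of matrices'', \emph{SIAM Journal on Matrix Analysis and Applications}, {\bf 28}, pp446--476, 2006.

\bibitem{ST} H. Soner and N. Touzi, ``A stochastic representation for mean curvature type geometric flows'', \emph{Annals of Probability}, {\bf 31}, pp1145--1165, 2003.

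\bibitem{Subag} E. Subag, ``Following the ground states of full-RSB spherical spin glasses'', \emph{Communications on Pure and Applied Mathematics}, {\bf 74}, pp1021--1044, 2021.

\bibitem{Yang} G. Yang, ``Tensor programs III: neural matrix laws'', arXiv:2009.10685, 2020.

\end{thebibliography}
\end{document}
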